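\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Sym}{\operatorname{Sym}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
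\numberwithin{equation}{section}

\title{Zoll Manifolds with Entire Grauert Tubes\\ are Symmetric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study real conics and lines in the projective algebraization of the tangent bundle of a Zoll manifold with an entire Grauert tube. As an application, we prove that every such manifold is isometric to a compact rank-one symmetric space. This settles the remaining types $\mathbb{HP}^n$, $n\ge3$, and $\mathbb{OP}^2$, by an argument that is the same for all types.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $m\ge2$. We call it a \emph{Zoll manifold} if
\begin{enumerate}[label=(\roman*)]
\item all of its unit-speed geodesics are periodic, and
\item they all have the same least period.
\end{enumerate}
The geodesics are not required to be simple. The basic examples are the compact rank-one symmetric spaces (CROSS) $S^n$, $\mathbb{RP}^n$, $\mathbb{CP}^n$, $\mathbb{HP}^n$ and $\mathbb{OP}^2$. The Bott--Samelson theorem assigns to a Zoll manifold with simple geodesics a CROSS with the same cohomology ring, its \emph{type}. The type does not determine the metric, since spheres carry infinite-dimensional families of Zoll metrics; see \cite{B78}.

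We say that $M$ has an \emph{entire Grauert tube} if $TM$ carries a complex structure for which
\[
\bC\longrightarrow TM,\qquad t+iy\longmapsto y\,\gamma'(t),
\]
is holomorphic for every geodesic $\gamma$ \cite{GS91,LS91,Sz91}. Every CROSS has this property \cite{PW91,Sz91}. The following question grew out of the work of Burns and Leung \cite{BL18} and is stated by Song in \cite{S25}.

\paragraph{Main Question.} Must a Zoll manifold with an entire Grauert tube be a CROSS?

\medskip
The answer is known to be positive for the types $S^n$ and $\mathbb{RP}^n$ (Burns--Leung \cite{BL18}), $\mathbb{CP}^n$ (Li--Song \cite{LS25}) and $\mathbb{HP}^2$ (Song \cite{S25}). More recently, Song \cite{S26} treated all types under the additional hypothesis that $M$ is Blaschke, that is, that its injectivity radius equals its diameter. A proof of the Blaschke conjecture itself has since been announced in \cite{O26}. Zoll manifolds need not be Blaschke, so these results leave the Main Question open for $\mathbb{HP}^n$, $n\ge3$, and for $\mathbb{OP}^2$.

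The proofs in \cite{BL18,LS25,S25,S26} compactify $TM$ to a projective manifold $X=TM\sqcup D$ and then recognize $X$ by a characterization theorem for Fano manifolds. The difficulty in the open cases is that the known numerical invariants of $X$ do not suffice to apply such a theorem. We avoid identifying $X$, and instead determine how the dual metric $g^*$ degenerates along $D$. There are four steps.
\begin{enumerate}
\item Extend $g^*$ to a holomorphic section of $\Sym^2T_X(-\log D)$, of rank one along $D$.
\item Use this tensor to show that two natural functions on the space of real conics of $X$ are critical only at geodesics. Comparing them shows that every real conic is immersed along its real locus.
\item Deduce that lines of $X$ through a general point of $M$ are null for the complexified metric. This bounds the rank of the next coefficient of $g^*$ along $D$.
\item Show that this bound forces the Jacobi operator to be parallel along every geodesic.
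\end{enumerate}
The outcome is a complete answer to the Main Question.

\begin{thm}\label{main}
A Zoll manifold has an entire Grauert tube if and only if it is isometric, after a constant rescaling, to one of $S^n$, $\mathbb{RP}^n$, $\mathbb{CP}^n$, $\mathbb{HP}^n$, $\mathbb{OP}^2$ with its canonical metric.
\end{thm}

The proof uses none of the previously known cases, and it does not use the Bott--Samelson theorem. Several of its ideas have precedents. The compactification is that of \cite{BL18}. Bend-and-break was applied to complexified geodesics in \cite{S26}, where the tangents of the resulting lines are shown to be null in the Blaschke case. Lemma~\ref{lem:stationary} is modeled on Lempert's stationary discs \cite{L81}. Evaluating symmetric tensors on conormal directions of minimal rational curves, as in Lemma~\ref{lem:isotropic}, is a familiar device; see \cite{HR04}. Step~2 in the proof of Theorem~\ref{thm:rank} was suggested by Mok's parallel transport of second fundamental forms along such curves \cite{M08}.

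\section{Geometry of the Tangent Bundle}

From now on, $(M,g)$ is a Zoll manifold of least period $2\pi$ with an entire Grauert tube. In this section we construct $X$, extend $g^*$ to it, and describe the extension along $D$. The material of \S\S\ref{ss:fol}--\ref{ss:BL} is due to Lempert--Sz\H{o}ke and Burns--Leung. We include short proofs of the statements whose precise form we need.

\subsection{The Riemann foliation}\label{ss:fol}

Let $UM$ be the unit tangent bundle. For $v\in UM$, let $\gamma_v$ be the geodesic with initial velocity $v$, and put $\phi_v(t+iy)=y\gamma_v'(t)$. The images of the upper half-plane under the maps $\phi_v$ are the leaves of the \emph{Riemann foliation} of $TM\setminus M$. Write $u$ for the norm function on $TM$ and $\Theta$ for the Liouville form.

A real normal Jacobi field $V$ along $\gamma_v$ is the same as a vector in the contact hyperplane of $T_vUM$. The derivative of $\phi_v(z)$ with respect to $v$ in this direction is the \emph{parallel vector field} $\zeta_V(z)$. We use the following facts from \cite[Section~5]{LS91}, which are also collected in \cite[Section~2]{BL18}.
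\begin{enumerate}[label=\textbf{(G\arabic*)},leftmargin=3.2em]
\item The map $N_{-1}(v)=-v$ is antiholomorphic. In particular $T^{1,0}_p(TM)=T_pM\otimes\bC$ for $p\in M$.
\item The function $u^2$ is strictly plurisubharmonic, so $TM$ is Stein. The function $u$ is plurisubharmonic, and $i(\partial-\bar\partial)u=\Theta/u$ on $TM\setminus M$.
\item The section $\zeta_V^{1,0}$ of $\phi_v^*T^{1,0}(TM)$ is holomorphic.
\end{enumerate}
Since $\Theta/u$ is the pullback of the contact form of $UM$, the kernel of $i\partial\bar\partial u$ on $TM\setminus M$ is exactly the tangent space of the leaf.

\subsection{Jacobi fields along a leaf}

Let $\cJ_v$ be the complexified space of normal Jacobi fields along $\gamma_v$. Extend $g=\langle\,,\rangle$ complex-bilinearly, and define a symplectic form and a Hermitian form on $\cJ_v$ by
\[
\Omega(V,W)=\langle V,W'\rangle-\langle V',W\rangle,\qquad h(V,W)=i\,\Omega(V,\overline W).
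\]
Put $V(z)=\zeta_V^{1,0}(z)$ for real $V$, and extend this complex-linearly to $\cJ_v$. For real $z$ it is the usual value of $V$. Set
\[
\cN_v(z)=\{V(z):V\in\cJ_v\},\qquad \Lambda_v(z)=\{V\in\cJ_v:V(z)=0\}.
\]
For real $z$ we have $\cN_v(z)=\gamma_v'(z)^\perp\otimes\bC$. For non-real $z$, the map $V\mapsto\zeta_V(z)$ identifies the real normal Jacobi fields with $\ker du\cap\ker\Theta$, so $\cN_v(z)=\ker\partial u$ by (G2). Thus $\cN_v$ is a holomorphic subbundle complementary to $\phi_v'$, and $\Lambda_v$ is a holomorphic curve of $(m-1)$-planes in $\cJ_v$, depending smoothly on $v$. It is $2\pi$-periodic, Lagrangian, and satisfies $\Lambda_v(\bar z)=\overline{\Lambda_v(z)}$, because all this holds on $\bR$.

Let $z\mapsto V_z$ be a local holomorphic section of $\Lambda_v$. Differentiating $V_t(t)=0$ gives
\begin{equation}\label{eq:der}
(\partial_zV_z)|_{z=t}\,(t)=-V_t'(t)\qquad(t\in\bR).
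\end{equation}

\begin{lem}\label{lem:siegel}
If $\im z>0$, then $h$ is positive definite on $\Lambda_v(z)$.
\end{lem}

\begin{proof}
The space $\Lambda_v(z)$ contains no nonzero real field. It is therefore transverse to its conjugate, so $h$ is nondegenerate on it, and the signature is constant on the upper half-plane. By \eqref{eq:der}, $h(V_{iy},V_{iy})=2y\,|V_0'(0)|^2+O(y^2)$, so $h$ is positive definite for small $y>0$.
\end{proof}

Recall the usual coordinates on the set of $h$-positive Lagrangian subspaces. If $V_1,\dots,V_{m-1}$ is an $h$-orthonormal basis of one of them and $W_a=\overline{V_a}$, then they are exactly the subspaces
\begin{equation}\label{eq:graph}
\operatorname{span}\Big\{V_a+\sum_bB_{ab}W_b\Big\}_{a},\qquad B=B^{\mathsf T},\quad\|B\|<1 .
\end{equation}
From now on we also regard $\Lambda_v$, $\cN_v$ and $V(\cdot)$ as functions of $w=e^{iz}$.

\subsection{The algebraization of Burns--Leung}\label{ss:BL}

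Let $\Delta$ be the unit disc and $G_t$ the geodesic flow. By the Zoll condition, the circle acts freely on $UM\times\Delta$ by $(v,w)\mapsto(G_tv,e^{-it}w)$. The map $\Phi(v,e^{iz})=\phi_v(z)$ identifies the quotient of $UM\times(\Delta\setminus0)$ with $TM\setminus M$. Adding the locus $w=0$ gives a closed manifold
\[
X=TM\sqcup D,\qquad D=UM/S^1,
\]
and a submersion $\Phi\colon UM\times\Delta\to X\setminus M$. Note that $D$ is connected.

\begin{prop}[Burns--Leung]\label{prop:BL}\leavevmode
\begin{enumerate}[label=\textbf{(\roman*)}]
\item $\Lambda_v(w)$ extends smoothly to $UM\times\Delta$, and $h$ is positive definite on it.
\item The complex structure extends to $X$, with $D$ a smooth divisor. The map $N_{-1}$ extends to an antiholomorphic involution preserving $D$.
\item If $s$ is a local equation of $D$, then $s\circ\Phi=w\chi$ with $\chi$ smooth and nowhere zero. In particular $u+\log|s|$ is smooth across $D$.
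\item $D$ is ample.
\end{enumerate}
\end{prop}

\begin{proof}
Locally in $v$, use \eqref{eq:graph} to write $\Lambda_v(w)$ as a matrix $B_v(w)$, holomorphic in $w\in\Delta\setminus0$ and of norm less than $1$. The singularity at $0$ is removable. The extension is smooth in $(v,w)$ by Cauchy's formula, and $\|B_v(0)\|<1$ by the maximum principle. This is (i).

Off $D$, the $(0,1)$-tangent space is $d\Phi(\Lambda_v(w)\oplus\bC\,\partial_{\bar w})$. By (i), this formula defines a smooth almost complex structure across $D$, which preserves the tangent bundle of $D$. It is integrable by continuity. The involution is given by $(v,w)\mapsto(-v,\bar w)$, and (ii) follows. The function $s\circ\Phi$ is holomorphic in $w$ with a simple zero at $0$, and $u\circ\Phi=-\log|w|$, which gives (iii).

By (iii), $\log\cosh u=u+\log(1+e^{-2u})-\log2$ defines a smooth Hermitian metric on $\cO_X(D)$. Its curvature is positive on $TM$ by (G2). At a point of $D$, the term $u$ contributes a semipositive form. On the tangent space of $D$ this form is a nonzero multiple of $\Omega$, hence positive. The second term contributes a positive multiple of $i\,ds\wedge d\bar s$. The sum is positive, and Kodaira's theorem gives (iv).
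\end{proof}

Each $\phi_v$ now closes up to a map $c_v\colon\bP^1\to X$ with
\[
c_v(e^{iz})=\phi_v(z),\qquad c_v^*D=[0]+[\infty],\qquad c_v^*T_X=T_{\bP^1}\oplus\cN_v,\qquad\cN_v\cong\cJ_v/\Lambda_v .
\]
We define an integer $k$, independent of $v$, by
\begin{equation}\label{eq:k}
-K_X\cdot c_v=m+1+k .
\end{equation}

For each $v$, take for $V_1,\dots,V_{m-1}$ an $h$-orthonormal basis of $\Lambda_v|_{w=0}$. From now on, $B_v(w)$ denotes the matrix of $\Lambda_v(w)$ in the corresponding coordinates \eqref{eq:graph}. A change of basis replaces $B_v$ by $UB_vU^{\mathsf T}$, with $U$ a constant unitary matrix.

\begin{lem}\label{lem:B}
We have $B_v(w)=wC_v(w)$, where $C_v$ is symmetric, holomorphic near $\overline\Delta$, and unitary on $\partial\Delta$. The function $\det C_v$ has exactly $k$ zeros in $\Delta$, counted with multiplicity. In particular $k\ge0$.
\end{lem}

\begin{proof}
For $|w|\le1$, the form $h$ is semipositive on $\Lambda_v(w)$, and it is negative definite on the span of the $W_a$. These spaces are thus transverse, so $B_v$ is holomorphic near $\overline\Delta$ and the $W_a(w)$ form a frame of $\cN_v$ there. For $|w|=1$ the form $h$ vanishes on $\Lambda_v(w)$, which means that $B_v(w)$ is unitary. By construction $B_v(0)=0$.

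Similarly, the $V_a(w)$ form a frame for $|w|\ge1$. On $\overline\Delta$ we have $V_a(w)=-\sum_bB_{ab}(w)W_b(w)$. Hence the number of zeros of $\det B_v$ in $\Delta$ is $\deg\cN_v=m-1+k$.
\end{proof}

\subsection{The dual metric at infinity}

Let $T_X(-\log D)$ be the bundle of vector fields tangent to $D$. In local coordinates $(s,x_1,\dots,x_{m-1})$ with $D=\{s=0\}$, it has the frame $s\partial_s,\partial_{x_1},\dots,\partial_{x_{m-1}}$. The restriction of $s\partial_s$ to $D$ is a nowhere zero section $\be$ of $T_X(-\log D)|_D$, independent of the coordinates. For the continuation of the metric to an entire tube, compare \cite{AB00} and, in the model cases, \cite[Section~2.2]{S26}.

\begin{prop}\label{prop:cometric}
The dual metric of $M$ extends to a holomorphic section $g^*$ of $\Sym^2T_X(-\log D)$, and
\begin{equation}\label{eq:res}
g^*|_D=-\be\otimes\be .
\end{equation}
In coordinates as above,
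\begin{equation}\label{eq:exp}
\begin{gathered}
g^*(ds,ds)=-s^2+O(s^3),\qquad g^*(ds,dx_a)=O(s^2),\\
g^*(dx_a,dx_b)=s\,\sigma_{ab}(x)+O(s^2).
\end{gathered}
\end{equation}
At $x=c_v(0)$, the symmetric form $\sigma_x=(\sigma_{ab}(x))$ on $T_x^*D$ has the same rank as $C_v(0)$.
\end{prop}

\begin{proof}
\noindent\textbf{Step 1. Extension along the leaves.}
Identify $\Lambda_v$ with $\cN_v^*$ by $V\mapsto\Omega(\cdot,V)$. Since $\Lambda_v$ is Lagrangian, the expression $\Omega(V_z,\partial_zV_z)$ depends only on the value of the section $V_z$. It is a holomorphic quadratic form on $\Lambda_v$, that is, a holomorphic section $\beta_v$ of $\Sym^2\cN_v$. At a real point $t$, the field $V_t$ corresponds to the covector $\langle\cdot,V_t'(t)\rangle$, and \eqref{eq:der} gives $\beta_v(V_t,V_t)=\langle V_t'(t),V_t'(t)\rangle$. Therefore
\begin{equation}\label{eq:gstar}
\phi_v'(z)\otimes\phi_v'(z)+\beta_v(z)
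\end{equation}
equals the dual metric for real $z$. It is smooth in $(v,z)$, holomorphic in $z$, and invariant under $(v,z)\mapsto(G_tv,z-t)$. Its restriction to $\im z\ge0$ thus defines a continuous tensor $g^*$ on $TM$, smooth off $M$.

\smallskip
\noindent\textbf{Step 2. Holomorphy.}
Let $f_1,f_2$ be holomorphic functions on $TM$, and let $H(v,z)$ be the value of \eqref{eq:gstar} on $(df_1,df_2)$. The derivative of $H$ with respect to $v$, restricted to $\Lambda_v(z)$, is a holomorphic section of $\Lambda_v^*$ over $\bC$. It vanishes for real $z$, because $H(v,t)$ is a smooth function of $\gamma_v(t)\in M$ alone. So it vanishes identically. Together with $\partial_{\bar z}H=0$, this says that $g^*(df_1,df_2)$ is holomorphic on $TM\setminus M$. Being continuous, it is holomorphic on $TM$. As $TM$ is Stein, global functions provide local coordinates, so $g^*$ is holomorphic.

\smallskip
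\noindent\textbf{Step 3. Behavior along $D$.}
Since $\partial_z=iw\partial_w$, formula \eqref{eq:gstar} becomes
\[
g^*=-w^2\,\frac{dc_v}{dw}\otimes\frac{dc_v}{dw}+w\,\tilde\beta_v(w),
\]
where $\tilde\beta_v(w)\in\Sym^2\cN_v(w)$ is smooth on $UM\times\Delta$. Using $\Omega(V_a,W_b)=-i\delta_{ab}$, we find that the matrix of $\tilde\beta_v$ in the frame \eqref{eq:graph} of $\Lambda_v$ is $B_v'(w)$. At $w=0$ this is $C_v(0)$, and $\cN_v$ is the tangent space of $D$ there. From $s\circ\Phi=w\chi$ we get $ds|_{\cN_v}=O(w)$ and $w\,ds(dc_v/dw)=s+O(s^2)$. This proves \eqref{eq:exp} and the statement about ranks. The remaining assertions follow from \eqref{eq:exp}.
\end{proof}

\section{Rational Curves on \texorpdfstring{$X$}{X}}

The goal of this section is the bound $\rk\sigma\le m-1-k$. For a map $c\colon\bP^1\to X$ we write
\[
\cT_c=c^*T_X(-\log D).
\]
Suppose that $c$ meets $D$ transversally, at the points $w_1,\dots,w_r$. There is then an exact sequence
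\begin{equation}\label{eq:log}
0\longrightarrow\cT_c\longrightarrow c^*T_X\longrightarrow\bigoplus_i N_{D/X}|_{c(w_i)}\longrightarrow0 .
\end{equation}
If $H^1(\cT_c)=0$, it follows that the space of maps is smooth at $c$ and that evaluation at the $w_i$ is transverse to $D^r$. The nearby maps sending each $w_i$ into $D$ then form a complex manifold with tangent space $H^0(\cT_c)$. The same holds when the source varies in a flat family of nodal curves, the $w_i$ being sections through smooth points, and the resulting manifold submerses onto the base of the family \cite[I.2.17, II.1.7]{K96}.

Fix $j$ such that $jD$ is very ample, and regard a basis $1,f_1,\dots,f_N$ of $H^0(X,jD)$ as functions on $TM$. Then $f=(f_1,\dots,f_N)$ embeds $TM$ as a closed subvariety of $\bC^N$, and $1+|f|$ is comparable to $e^{ju}$. Where a curve $c$ meets $D$ with multiplicity $a$, the map $f\circ c$ has a pole of order exactly $ja$.

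\subsection{Real conics}

A \emph{real conic} is a holomorphic map $c\colon\bP^1\to X$ such that
\[
c^*D=[0]+[\infty],\qquad c(1/\bar w)=N_{-1}c(w).
\]
Let $\cM$ be the space of real conics, with the topology of uniform convergence. It contains the compact connected set $\Sigma=\{c_v:v\in UM\}$.

For $c\in\cM$, the field $\dot c=iw\,dc/dw$ is a holomorphic section of $\cT_c$ with $\dot c(0)=i\be$. On the unit circle it is the velocity of the loop $t\mapsto c(e^{it})$ in $M$. We define
\[
\nu(c)=\dot c(1)\in TM,\qquad \rho(c)=\lim_{w\to0}|w|\,e^{u(c(w))}.
\]
By Proposition~\ref{prop:BL}(iii), the limit exists and is positive, with
\begin{equation}\label{eq:rho}
\log\rho(c)=(u+\log|s|)(c(0))-\log|(s\circ c)'(0)| .
\end{equation}

\begin{lem}\label{lem:schwarz}
If $c\in\Sigma$, then $\rho(c)=1$ and $|\dot c|=1$ on the unit circle. If $c\in\cM\setminus\Sigma$, then $\rho(c)<1$ and $|\dot c|<1$ on the unit circle.
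\end{lem}

\begin{proof}
The first assertion is clear. For any $c\in\cM$, the function $\psi=u\circ c+\log|w|$ is continuous on $\overline\Delta$, subharmonic in $\Delta$, and zero on $\partial\Delta$. So either $\psi\equiv0$ or $\psi<0$ in $\Delta$.

In the first case $u\circ c$ is positive and harmonic on $\Delta\setminus0$, so $c$ is tangent there to the kernel of $i\partial\bar\partial u$. Hence $c(w)=\Phi(v,\varphi(w))$ for a fixed $v$ and a holomorphic $\varphi$ with $|\varphi(w)|=|w|$. Thus $\varphi$ is a rotation and $c\in\Sigma$.

In the second case $\rho(c)=e^{\psi(0)}<1$. By the maximum principle there is $\kappa>0$ with $\psi\le\kappa\log|w|$ for $1/2\le|w|\le1$. This reads $u(c(e^{i(t+iy)}))\le(1-\kappa)y$ for small $y>0$. The complex structure sends a vector tangent to $M$ to its vertical lift, so the left side is $y|\dot c(e^{it})|+O(y^2)$. Hence $|\dot c|\le1-\kappa$.
\end{proof}

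\begin{lem}\label{lem:proper}
For each $a>0$, the subsets $\{\rho\ge a\}$ and $\{|\nu|\ge a\}$ of $\cM$ are compact.
\end{lem}

\begin{proof}
For $c\in\cM$ we have $f\circ c=\sum_{|l|\le j}a_lw^l$ with $|a_l|\le\max_M|f|$, and $\rho(c)^j$ is comparable to $|a_{-j}|$. Given a sequence $c_i$ in $\cM$, pass to a subsequence along which the coefficients converge. The limit is $f\circ c$ for a map $c\colon\bP^1\to X$ with $c(\bC^*)\subset TM$ and $c(1/\bar w)=N_{-1}c(w)$. Its poles have order at most $j$, so either $c^*D=[0]+[\infty]$ or $c$ is constant.

If $c$ is constant, then $\rho(c_i)\to0$ and $|\nu(c_i)|\to0$. Otherwise $c\in\cM$. The homogeneous coordinates $w^j(1,f\circ c_i)$, viewed as forms of degree $2j$, then converge to forms without a common zero on $\bP^1$. So $c_i\to c$ uniformly.
\end{proof}

The involution $N_{-1}$ induces real structures on $H^0(\cT_c)$ and $H^0(\cT_c^*)$. A section is real precisely when it takes values in $TM$, respectively $T^*M$, along the unit circle.

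\begin{lem}\label{lem:stationary}
The bundle $\cT_c$ is globally generated for every $c\in\cM$, and it is ample if $c\notin\Sigma$.
\end{lem}

\begin{proof}
Let $\eta\ne0$ be a real section of $\cT_c^*$. The functions $g^*(\eta,\eta)$ and $\eta(\dot c)$ are holomorphic on $\bP^1$, hence constant. Evaluating at $w=0$ and using \eqref{eq:res}, we get $g^*(\eta,\eta)=\eta(\dot c)^2$. On the unit circle this gives
\[
0<|\eta|^2=\eta(\dot c)^2\le|\eta|^2|\dot c|^2 .
\]
By Lemma~\ref{lem:schwarz}, $c\in\Sigma$ and equality holds. So $\eta$ is a constant multiple of $\langle\dot c,\cdot\rangle$ on the circle. Thus $h^0(\cT_c^*)\le1$ always, and $h^0(\cT_c^*)=0$ if $c\notin\Sigma$. Writing $\cT_c=\bigoplus\cO(d_a)$, we get all $d_a\ge0$ in general, and all $d_a\ge1$ if $c\notin\Sigma$.
\end{proof}

\begin{lem}\label{lem:subm}
The space $\cM$ is a smooth manifold. The maps $\rho\colon\cM\to\bR$ and $\nu\colon\cM\to TM$ are submersions on $\cM\setminus\Sigma$.
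\end{lem}

\begin{proof}
Since $H^1(\cT_c)=0$, the space $\cM$ is locally the fixed set of an antiholomorphic involution of a complex manifold. Its tangent space at $c$ consists of the real sections of $\cT_c$.

Let $c\notin\Sigma$. Then $H^1(\cT_c(-2))=0$, so a section can be prescribed arbitrarily on any effective divisor of degree two. For the divisor $2[1]$, taking real parts shows that real sections realize every real $1$-jet at $w=1$. Hence $d\nu$ is surjective. For the divisor $[0]+[\infty]$, we obtain a real section $Y$ with $Y(0)=\be$. Along $Y$, the point $c(0)$ is fixed to first order, while $(s\circ c)'(0)$ has logarithmic derivative $1$. By \eqref{eq:rho}, $d\log\rho(Y)=-1$.
\end{proof}

\begin{thm}\label{thm:nocusp}
Every real conic $c$ satisfies $\nu(c)\neq0$ and $-K_X\cdot c=m+1+k$.
\end{thm}

\begin{proof}
We use cohomology with coefficients in $\bZ/2$. Let $\check H^*(\Sigma)$ be the direct limit of the cohomology groups of the open neighborhoods of $\Sigma$ in $\cM$.

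By Lemmas~\ref{lem:schwarz}, \ref{lem:proper} and~\ref{lem:subm}, the map $\rho\colon\cM\setminus\Sigma\to(0,1)$ is a proper submersion. It is therefore a trivial fibration, possibly with empty fiber. So for $0<a<1$ the inclusion $\{\rho>a\}\subset\cM$ is a homotopy equivalence. By Lemma~\ref{lem:proper} these sets form a basis of neighborhoods of $\Sigma$. Hence restriction is an isomorphism
\[
H^*(\cM)\xrightarrow{\ \sim\ }\check H^*(\Sigma).
\]
In particular $\cM$ is connected, and the formula for $-K_X\cdot c$ follows from \eqref{eq:k}.

Let $\mathcal A\subset\cM$ be the preimage of the zero section under $\nu$. It is disjoint from $\Sigma$, so it is a closed submanifold of codimension $m$. By the same three lemmas, $|\nu|\colon\cM\setminus(\mathcal A\cup\Sigma)\to(0,1)$ is a proper submersion. Repeating the argument with $|\nu|$ in place of $\rho$, we find that restriction is an isomorphism
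\[
H^*(\cM\setminus\mathcal A)\xrightarrow{\ \sim\ }\check H^*(\Sigma).
\]
It follows that $H^*(\cM,\cM\setminus\mathcal A)=0$. The Thom isomorphism gives $H^0(\mathcal A)\cong H^m(\cM,\cM\setminus\mathcal A)=0$, so $\mathcal A$ is empty.
\end{proof}

\subsection{Lines are null}

A \emph{line} is a holomorphic map $\ell\colon\bP^1\to X$ with $\ell^*D=[\infty]$. We write $t$ for the complex affine coordinate on its source and $\ell'=d\ell/dt$. Then $t\ell'$ is a section of $\cT_\ell$ with value $-\be$ at $\infty$.

Rational curves of bounded degree that are not free lie in a proper closed algebraic subset of $X$ \cite[II.3.10--3.11]{K96}. So there is a nonempty Zariski open set $X^\circ\subset X\setminus D$ such that $\ell^*T_X$ is globally generated for every line with $\ell(0)\in X^\circ$. Let $\cL$ be the space of these lines and $\cL_p=\{\ell\in\cL:\ell(0)=p\}$. Since $M$ is totally real of maximal dimension, $M\cap X^\circ\neq\varnothing$. Define
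\[
\tau\colon\cL_p\longrightarrow T_pX,\qquad\tau(\ell)=\ell'(0).
\]

\begin{lem}\label{lem:exist}
If $k\ge1$ and $p\in M\cap X^\circ$, then $\cL_p\ne\varnothing$.
\end{lem}

\begin{proof}
Take $v\in U_pM$ and a point $w_1$ with $c_v(w_1)\ne p$. The deformations of $c_v$ that fix the images of $1$ and $w_1$ have dimension at least $-K_X\cdot c_v-m=k+1\ge2$. By bend-and-break \cite[Proposition~3.2]{D01}, $c_v$ is numerically equivalent to a reducible or nonreduced effective cycle of rational curves passing through $p$. Since $D$ is ample and $D\cdot c_v=2$, every component has degree one. The normalization of a component through $p$, suitably parametrized, belongs to $\cL_p$.
\end{proof}

For $\ell\in\cL$, let $\cT_\ell^+\subset\cT_\ell$ be the sum of the summands of positive degree, and put
\[
A_\ell=H^0(\cT_\ell^*),\qquad P_\ell=H^0\bigl(\cT_\ell(-[\infty])\bigr).
\]

\begin{lem}\label{lem:isotropic}
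Let $p\in X^\circ$ and $\ell\in\cL_p$.
\begin{enumerate}[label=\textbf{(\roman*)}]
\item $\cT_\ell$ is globally generated. Hence $\cL$ is a complex manifold, and the evaluations $\cL\to X$ at $0$ and $\cL\to D$ at $\infty$ are submersions.
\item If $\eta\in A_\ell$, then $g^*\eta\in P_\ell$ and $g^*(\eta,\eta)=0$.
\item If $\xi\in T_p^*X$ annihilates the image of $d\tau_\ell$, then $g^*(\xi,\xi)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The section $t^2\ell'$ of $\ell^*T_X$ vanishes at $0$ and is transverse to $D$ at $\infty$. Twisting \eqref{eq:log} by $-[0]$ thus gives $H^1(\cT_\ell(-1))=0$, which proves (i).

For (ii), the function $\eta(t\ell')$ is constant and vanishes at $0$. So $\eta(\be)=0$ at $\infty$, and $g^*\eta$ vanishes at $\infty$ by \eqref{eq:res}. The constant $g^*(\eta,\eta)$ is therefore zero.

Finally, $T_\ell\cL_p=H^0(\cT_\ell(-[0]))=tP_\ell$ and $d\tau(tY)=Y(0)$. So the image of $d\tau_\ell$ is the fiber of $\cT_\ell^+$ at $0$. Its annihilator is $\{\eta(0):\eta\in A_\ell\}$, and (iii) follows from (ii).
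\end{proof}

\begin{prop}\label{prop:glue}
Let $p\in M\cap X^\circ$ and $\ell_0\in\cL_p$. Then $-K_X\cdot\ell_0=\frac12(m+1+k)$, and the vector $\tau(\ell_0)\in T_pM\otimes\bC$ is not real. In particular it is nonzero.
\end{prop}

\begin{proof}
\noindent\textbf{Step 1. Smoothing a line and its conjugate.}
Let $\Gamma_\epsilon\subset\bP^2$ be the closure of $\{(a,b)\in\bC^2:ab=\epsilon\}$. For $\ell\in\cL_p$, define $F_\ell\colon\Gamma_0\to X$ by
\[
F_\ell(a,0)=\ell(a),\qquad F_\ell(0,b)=N_{-1}\ell(\bar b).
\]
The bundle $F_\ell^*T_X(-\log D)$ is globally generated on both components, so its $H^1$ vanishes. Consider the pairs $(\epsilon,F)$ where $F\colon\Gamma_\epsilon\to X$ sends both points at infinity into $D$. Near $(0,F_{\ell_0})$ they form a complex manifold on which $\epsilon$ is a submersion. This manifold has the antiholomorphic involution
\[
(\epsilon,F)\longmapsto\bigl(\bar\epsilon,\ (a,b)\mapsto N_{-1}F(\bar b,\bar a)\bigr),
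\]
whose fixed set contains the points $(0,F_\ell)$ and submerses onto a real interval. We thus get a continuous family of fixed points $(\epsilon,F_{\ell,\epsilon})$, for $\ell$ near $\ell_0$ and small real $\epsilon$, with $F_{\ell,0}=F_\ell$. For small $\delta>0$, the map
\[
c_{\ell,\delta}(w)=F_{\ell,\delta^2}(\delta w,\delta/w)
\]
has degree two with respect to $D$ and is a real conic. Its anticanonical degree is twice that of $\ell_0$, so Theorem~\ref{thm:nocusp} gives the first assertion.

\smallskip
\noindent\textbf{Step 2. The velocity of the smoothing.}
Choose holomorphic coordinates at $p$ in which $N_{-1}$ is complex conjugation. For a small fixed $r$, all the maps $F_{\ell,\delta^2}$ send $\{|a|,|b|\le r\}$ into a bounded part of the chart. Their Laurent expansions on this annulus have the form
\[
F_{\ell,\delta^2}=\alpha_0+\sum_{l\ge1}\bigl(\alpha_la^l+\bar\alpha_lb^l\bigr).
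\]
By Cauchy's formula on $|a|=r$, the numbers $r^l|\alpha_l|$ are uniformly bounded, and $\alpha_1\to\tau(\ell)$ as $\delta\to0$. Therefore, uniformly for $\ell$ near $\ell_0$,
\begin{equation}\label{eq:limit}
-\frac{\nu(c_{\ell,\delta})}{2\delta}=\sum_{l\ge1}l\,\delta^{l-1}\im\alpha_l\ \longrightarrow\ \im\tau(\ell).
\end{equation}

\smallskip
\noindent\textbf{Step 3. Excluding a real tangent.}
The map $\im\tau\colon\cL_p\to T_pM$ is a submersion. Indeed, a real covector $\xi$ that annihilates the image of its differential also annihilates the complex subspace $d\tau(T_\ell\cL_p)$. Then $g^*(\xi,\xi)=0$ by Lemma~\ref{lem:isotropic}(iii), so $\xi=0$.

Suppose that $\im\tau(\ell_0)=0$. Choose a small closed $m$-ball in $\cL_p$ through $\ell_0$ that $\im\tau$ maps diffeomorphically onto a ball centered at $0$. By \eqref{eq:limit} and the Brouwer degree, for small $\delta$ there is $\ell$ in this ball with $\nu(c_{\ell,\delta})=0$. This contradicts Theorem~\ref{thm:nocusp}.
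\end{proof}

\begin{prop}\label{prop:null}
Let $p\in M\cap X^\circ$. Then $\langle\tau(\ell),\tau(\ell)\rangle=0$ for all $\ell\in\cL_p$. Moreover, for $\ell$ in a dense open subset of $\cL_p$,
\begin{equation}\label{eq:split}
\cT_\ell\cong\cO(1)^{m-q}\oplus\cO^{q},\qquad q=\tfrac12(m+1-k).
\end{equation}
\end{prop}

\begin{proof}
The union of $\cL_p$ and the constant map $p$ is the affine variety of all polynomial maps $f(p)+\sum_{l=1}^ja_lt^l$ with values in $f(TM)$. The group $\bC^*$ acts on it by rescaling $t$, and $\tau$ is homogeneous of degree one. Every orbit in $\cL_p$ meets the compact set $S=\{\max_l|a_l|^{1/l}=1\}$.

Assume that $\cL_p\neq\varnothing$. The $\bC^*$-invariant function $|\langle\tau,\tau\rangle|/\langle\tau,\bar\tau\rangle$ attains a maximum $\lambda\in[0,1]$ at some $\ell$. Suppose that $\lambda>0$. After rescaling, $v=\tau(\ell)$ satisfies $\langle v,\bar v\rangle=1$ and $\langle v,v\rangle=\lambda$. Since $\ell$ is a critical point,
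\[
\re\langle v-\lambda\bar v,\,y\rangle=0\qquad\text{for all }y\in d\tau(T_\ell\cL_p).
\]
This subspace is complex, so $\langle v-\lambda\bar v,\cdot\rangle$ annihilates it. Lemma~\ref{lem:isotropic}(iii) gives
\[
0=\langle v-\lambda\bar v,\,v-\lambda\bar v\rangle=\lambda^3-\lambda .
\]
Thus $\lambda=1$, which means that $v$ is real. This contradicts Proposition~\ref{prop:glue}, so $\lambda=0$.

As $|\tau|$ has a positive lower bound on $S$, the fibers of $\tau$ are compact affine varieties, hence finite. So $\tau$ is an immersion on a dense open set. The kernel of $d\tau_\ell$ is $H^0(\cT_\ell(-2[0]))$, so on that set $\cT_\ell\cong\cO(1)^{m-q}\oplus\cO^q$ for some $q$. Finally, $m-q+1=-K_X\cdot\ell=\frac12(m+1+k)$ by \eqref{eq:log} and Proposition~\ref{prop:glue}.
\end{proof}

\subsection{The rank of \texorpdfstring{$\sigma$}{sigma}}

\begin{thm}\label{thm:rank}
For every $x\in D$ we have $\rk\sigma_x\le m-1-k$.
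\end{thm}

\begin{proof}
There is nothing to prove if $k=0$, so let $k\ge1$. Fix $p\in M\cap X^\circ$. By Lemma~\ref{lem:exist} and Proposition~\ref{prop:null}, some $\ell_0\in\cL_p$ satisfies \eqref{eq:split}. This splitting type is an open condition, so it holds on a small connected neighborhood $\cW$ of $\ell_0$ in $\cL$. Near $p$ the tensor $g^*$ is nondegenerate. Its inverse is a holomorphic metric extending $g$, which we again write $\langle\,,\rangle$, with Levi-Civita connection $\nabla$.

\smallskip
\noindent\textbf{Step 1. The velocity of a line lies in $g^*A_\ell$.}
The holomorphic function $\ell\mapsto\langle\ell'(0),\ell'(0)\rangle$ on $\cW$ vanishes whenever $\ell(0)\in M$, by Proposition~\ref{prop:null}. Evaluation at $0$ is a submersion, so this locus has the form $\bR^m\times\bC^d$ in suitable local coordinates. The function therefore vanishes on all of $\cW$.

Let $\ell\in\cW$ and $Y\in P_\ell$. Differentiating in the direction $tY$ gives $\langle\ell'(0),Y(0)\rangle=0$. So $\langle\ell'(0),\cdot\rangle$ annihilates the fiber of $\cT^+_\ell$ at $0$, and it equals $\eta(0)$ for some $\eta\in A_\ell$. The section $\ell'-g^*\eta$ vanishes at $0$, and also at $\infty$ by Lemma~\ref{lem:isotropic}(ii). By \eqref{eq:split},
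\begin{equation}\label{eq:geod}
\ell'=g^*\eta .
\end{equation}

\smallskip
\noindent\textbf{Step 2. The metric is constant on $P_\ell$.}
For small $t$, define a holomorphic $1$-form on $\cW$ by
\[
\theta_t(Y)=\langle\ell'(t),Y(t)\rangle,\qquad Y\in T_\ell\cW=H^0(\cT_\ell).
\]
By \eqref{eq:geod}, $\theta_t(Y)$ is the value at $t$ of the constant function $\eta(Y)$. So $\theta_t$ is independent of $t$, and hence so is
\[
d\theta_t(Y_1,Y_2)=\langle\nabla_tY_1,Y_2\rangle-\langle\nabla_tY_2,Y_1\rangle .
\]
For $Y\in P_\ell$, both $tY$ and $Y$ are tangent to $\cW$, and $d\theta_t(tY,Y)=\langle Y(t),Y(t)\rangle$. Thus the symmetric form $\langle Y_1(t),Y_2(t)\rangle$ on $P_\ell$ does not depend on $t$.

\smallskip
\noindent\textbf{Step 3. An isotropic subspace for $\sigma$.}
Fix $\ell\in\cW$ and put $x=\ell(\infty)$. By \eqref{eq:split}, $\cT_\ell^+=P_\ell\otimes\cO([\infty])$. The $q$-dimensional subspace $g^*A_\ell\subset P_\ell$ therefore defines a subbundle $\mathcal R\subset\cT_\ell^+$ of rank $q$. By \eqref{eq:geod}, $t\ell'$ is a section of $\mathcal R$, so $\be\in\mathcal R_\infty$.

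For small $t$, the fiber $\mathcal R_t$ is the orthogonal complement of the fiber of $\cT_\ell^+$, because $A_\ell$ spans the annihilator of $\cT_\ell^+$. So $g^*A_\ell$ is the radical of the form in Step~2. Choose an orthonormal basis $Y_1,\dots,Y_{m-2q}$ of a complement to it in $P_\ell$. If $t$ is small and a covector $\xi$ annihilates $\mathcal R_t$, then $g^*\xi$ lies in $\cT_\ell^+$ and is congruent to $\sum_a\xi(Y_a)Y_a$ modulo $\mathcal R_t$. Hence
\begin{equation}\label{eq:squares}
g^*(\xi,\xi)=\sum_{a=1}^{m-2q}\xi(Y_a)^2 .
\end{equation}
By analytic continuation, \eqref{eq:squares} holds on the annihilator $\mathcal I\subset\cT_\ell^*$ of $\mathcal R$ over all of $\bP^1$.

Since $\be\in\mathcal R_\infty$, the fiber $\mathcal I_\infty$ lies in the span $T_x^*D$ of the $dx_a$. It has dimension $m-q$, hence codimension $q-1$ there. A holomorphic section of $\mathcal I$ near $\infty$ has the form $\xi=\xi_0\,ds/s+\sum\xi_a\,dx_a$ with $\xi_0=O(s)$, where $s$ also serves as a local coordinate on the line. By \eqref{eq:exp},
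\[
g^*(\xi,\xi)=s\,\sigma_x\bigl(\xi(\infty),\xi(\infty)\bigr)+O(s^2).
\]
The right side of \eqref{eq:squares} is $O(s^2)$, because each $Y_a$ vanishes at $\infty$. So $\sigma_x$ vanishes on $\mathcal I_\infty$. A symmetric form with an isotropic subspace of codimension $q-1$ has rank at most $2(q-1)$, and therefore
\[
\rk\sigma_x\le2q-2=m-1-k .
\]
By Lemma~\ref{lem:isotropic}(i), the points $x=\ell(\infty)$ with $\ell\in\cW$ fill an open subset of $D$. Since $D$ is connected and the minors of $\sigma$ are holomorphic, the bound holds everywhere.
\end{proof}

\section{Main Result for All Types}

By Theorem~\ref{thm:rank} and Proposition~\ref{prop:cometric}, the matrix $C_v(0)$ has corank at least $k$ for every $v\in UM$. By Lemma~\ref{lem:B}, this accounts for all the zeros of $\det C_v$. The following proposition converts this into a statement about curvature.

\begin{prop}\label{prop:curv}
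Suppose that $C_v(0)$ has corank at least $k$. Then the normal Jacobi operator $R(\cdot,\gamma_v')\gamma_v'$ is parallel along $\gamma_v$. Its eigenvalues are $1/4$, with multiplicity $m-1-k$, and $1$, with multiplicity $k$.
\end{prop}

\begin{proof}
\noindent\textbf{Step 1. The matrix $B_v$.}
Let $r\ge k$ be the corank. Choose the orthonormal basis $V_a$ so that the last $r$ columns of $C_v(0)$ vanish. Then
\[
Q(w)=C_v(w)\operatorname{diag}(I_{m-1-r},\,w^{-1}I_r)
\]
is holomorphic near $\overline\Delta$ and unitary on $\partial\Delta$, and $\det Q$ has $k-r$ zeros in $\Delta$. So $r=k$ and $Q$ is invertible on $\overline\Delta$. The harmonic functions $Q^{-1}$ and $\overline Q^{\mathsf T}$ agree on $\partial\Delta$, hence on $\Delta$. One is holomorphic and the other antiholomorphic, so $Q$ is a constant unitary matrix.

Since $Q\operatorname{diag}(I,wI)$ is symmetric for all $w$, the matrix $Q$ is block diagonal with symmetric blocks. A symmetric unitary matrix has the form $UU^{\mathsf T}$ with $U$ unitary. After a further change of basis we therefore have
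\[
B_v(w)=\operatorname{diag}(wI_{m-1-k},\,w^2I_k).
\]

\smallskip
\noindent\textbf{Step 2. A parallel frame.}
Write the diagonal entries as $w^{2\lambda_a}$, with $\lambda_a\in\{1/2,1\}$. By the definition of $\Lambda_v$,
\[
V_a(t)+e^{2i\lambda_at}\,\overline{V_a(t)}=0\qquad(t\in\bR).
\]
Hence $V_a(t)=ie^{i\lambda_at}E_a(t)$ for real normal vector fields $E_a$ along $\gamma_v$. The relations $h(V_a,V_b)=\delta_{ab}$ become
\[
(\lambda_a+\lambda_b)\langle E_a,E_b\rangle+i\bigl(\langle E_a,E_b'\rangle-\langle E_a',E_b\rangle\bigr)=\delta_{ab}.
\]
By the real part, the $E_a$ form an orthogonal frame of $\gamma_v'^\perp$ with constant lengths, so $\langle E_a',E_b\rangle$ is skew-symmetric in $a,b$. By the imaginary part it is symmetric. Thus each $E_a$ is parallel, and the Jacobi equation for $V_a$ reads $R(E_a,\gamma_v')\gamma_v'=\lambda_a^2E_a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
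Every CROSS is Zoll and has an entire Grauert tube \cite{PW91,Sz91}. Conversely, let $M$ be Zoll with an entire Grauert tube, scaled to have least period $2\pi$. By Proposition~\ref{prop:curv}, $(\nabla_vR)(\cdot,v)v=0$ for all $v\in TM$. It is classical that this implies $\nabla R=0$ \cite[Proposition~2.35]{B78}. The sectional curvatures lie in $[1/4,1]$, so the universal cover $\widetilde M$ is a simply connected CROSS.

The minimal displacement of a nontrivial deck transformation is the length of a closed geodesic of $M$, and so is at least $2\pi$. If $k\ge1$, then $\widetilde M$ has maximal curvature $1$ and diameter $\pi$, so $M=\widetilde M$. If $k=0$, then $\widetilde M$ is the round sphere of diameter $2\pi$, and the only possible nontrivial deck transformation is the antipodal map. In either case $M$ is a CROSS.
\end{proof}

For manifolds covered by a sphere, condition (ii) in the definition of a Zoll manifold can be dropped.

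\begin{cor}
Let $M$ be a closed Riemannian manifold with an entire Grauert tube, all of whose geodesics are closed. If its universal cover is homeomorphic to $S^m$, with $m=2$ or $m\ge4$, then $M$ has constant positive curvature.
\end{cor}

\begin{proof}
The covering is finite, so all geodesics of $\widetilde M$ are closed, and the complex structure lifts to $T\widetilde M$. By \cite{GG81} for $m=2$ and \cite{RW17} for $m\ge4$, a metric on a topological sphere with all geodesics closed is Zoll. Now apply Theorem~\ref{main} to $\widetilde M$.
\end{proof}

\begin{rem}
The preprint \cite{Di26} supplies the corresponding input for $m=3$. In general, Berger's conjecture predicts that a simply connected manifold with all geodesics closed is Zoll. Wherever it holds for $\widetilde M$, the same argument shows that $M$ is locally isometric to a CROSS. We do not prove any new case of that conjecture here.
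\end{rem}

\end{document}
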